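\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ent}{Ent}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hz}{\hat{0}}
\newcommand{\ho}{\hat{1}}

\title[Searching in posets in polynomial time]{Searching in posets with $O(\log N)$ queries in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The search problem in a finite poset $P$ is to identify an unknown ideal of $P$ by asking which elements belong to it. If $P$ has $N$ ideals, then $\log_2 N$ queries are necessary, and Linial and Saks proved in 1985 that $O(\log N)$ queries suffice. Their strategy relies on counting ideals, and polynomial-time strategies with this guarantee were known only for special classes of posets. In this paper, we give a deterministic polynomial-time algorithm that asks at most $22\log_2 N$ queries in every poset. The algorithm applies the majority rule in the median graph of ideals, with the true weights of the halfspaces replaced by the maximizer of a concave relaxation of entropy. To analyze it, we establish two properties of this relaxation: it is at least as concave as the entropy of any single coordinate, and its maximum is at most $10\log_2 N$. The second property also gives a deterministic constant-factor approximation of $\log N$.
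\end{abstract}

\maketitle

\section{Introduction}

Searching a sorted table is one of the basic problems of computer science. Its version for partially sorted tables is the \emph{data location problem} of Linial and Saks~\cite{LiSa1}: real numbers are stored at the elements of a known poset $P$ in an order-preserving way, and one must decide whether a given number $\alpha$ is present by reading few entries. The elements storing numbers smaller than $\alpha$ form an ideal of $P$. Thus the problem reduces to the \emph{search problem}: identify an unknown ideal $I$ of $P$ by queries of the form ``is $e\in I$?''. It can also be read as learning a monotone Boolean function on $P$. Binary search is the case of a chain, and the case of the Boolean lattice was solved by Hansel~\cite{Ha}.

If $P$ has $N$ ideals, every strategy needs $\log N$ queries in the worst case (all logarithms are binary). Linial and Saks~\cite{LiSa2} proved that every poset has a \emph{central element}, one that belongs to a fraction between $\delta_0$ and $1-\delta_0$ of the ideals, where $\delta_0=(3-\log 5)/4\approx 0.17$. Querying such elements identifies $I$ with about $3.73\log N$ queries. This does not give an efficient algorithm, since counting ideals is $\#$P-complete~\cite{PrBa}. Faigle, Lov\'asz, Schrader, and Tur\'an~\cite{FLST} took up the problem of attaining $O(\log N)$ queries in polynomial time. They solved it for series-parallel and interval orders and gave indications that the general case might be hard. To our knowledge, the general case has been open since then.

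In this paper, we solve this problem for all posets. We view the ideals of $P$ as the vertices of a median graph, whose $\Theta$-classes are the elements of $P$. A query then asks which of two complementary halfspaces contains the target. B\'en\'eteau, Chalopin, Chepoi, and Vax\`es~\cite{BCCV} showed how to find medians of a median graph from the weights of its halfspaces alone, using the majority rule of~\cite{BaBa,SoCh}. They also observed that the rule can be applied directly to an event structure, of which a poset is the conflict-free case, without constructing the graph. This is our starting point.

\subsection*{Our results and motivation}
Our main result (Theorem~\ref{main}) is a deterministic algorithm that runs in time polynomial in $|P|$ and identifies the unknown ideal with at most $22\log N$ queries.

To see why the majority rule is relevant, give equal weights to all ideals consistent with the answers so far, and let $M$ be their median. An answer that contradicts $M$ discards at least half of these ideals. Now partition $P$ into $w$ chains, where $w\le\log N$ is the width of $P$, and query the two elements between which $M$ cuts one of the chains. Either an answer contradicts $M$, or the chain is settled. This gives $2w+2\log N$ queries, but it requires the weights of the halfspaces, which are $\#$P-hard to compute.

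The argument of~\cite{BCCV} showing that the majoritary elements form an ideal uses only the monotonicity of the weights. It therefore applies to any point $x$ of the order polytope of $P$. We choose for $x$ the maximizer of an explicit concave function $\Psi$, called the \emph{relaxed entropy}. The main technical work is to prove two properties of $\Psi$. First, $\Psi$ stays concave after subtracting the binary entropy of any one coordinate (Theorem~\ref{concave}). Hence each answer contradicting the majority lowers the maximum of $\Psi$ by about one bit, as it would for the true entropy. Second, the maximum of $\Psi$ is $O(\log N)$ (Theorem~\ref{upper}). For this, we round an arbitrary point $x$ to a random ideal whose entropy is comparable to $\Psi(x)$.

The same properties give a constant-factor approximation of $\log N$, and an efficient search with $O(\log N)$ queries in the model where one proposes an ideal and receives an element on which it is wrong.

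\subsection*{Related work}
Central elements were introduced by Sands~\cite{Sa}, who treated posets of bounded height. Besides the classes of~\cite{FLST}, efficient search with $O(\log N)$ queries is known for 2-dimensional orders~\cite{Ste}. For an arbitrary poset with $n$ elements, the best polynomial-time guarantee that we know is $O(w\log(1+n/w))$ queries. It is obtained by a binary search in each chain of a Dilworth partition, or in expectation by random probing~\cite{Tao}. This bound can be of order $\log^2N$, for instance for a stack of $2^w$ antichains of size $w$.

An approximation scheme for counting ideals would give a randomized solution, but this counting problem is equivalent to $\#$BIS, the approximate counting of independent sets in bipartite graphs~\cite{DGGJ}. Its relation to central elements was studied in~\cite{DMRT}. Our algorithm neither uses such a scheme nor finds central elements. Prediction by majority is the halving algorithm of learning theory~\cite{Li}, and querying medians is the basis of binary search in graphs~\cite{EKS}.

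The closest precedent for our plan is sorting under partial information. There, Kahn and Saks~\cite{KaSa} proved that balanced comparisons exist, and Kahn and Kim~\cite{KaKi} obtained an efficient algorithm by replacing the number of linear extensions with a convex program based on graph entropy. Concave upper bounds on entropy, obtained by dropping conditions in the chain rule and averaging over orders, were introduced for graphical models by Globerson and Jaakkola~\cite{GlJa}, and $\Psi$ is a bound of this type. Revealing variables in a random order is familiar from Radhakrishnan's proof of Br\'egman's theorem~\cite{Ra}. Bounding mistakes through a strongly concave potential is standard in online learning. What is new here is the choice of $\Psi$ and Theorems~\ref{concave} and~\ref{upper}.

\section{Preliminaries}

Throughout, $P$ is a poset with $n\ge1$ elements, given by its order relation. An \emph{ideal} is a set $I\subseteq P$ such that $e<f$ and $f\in I$ imply $e\in I$. A \emph{filter} is the complement of an ideal. We denote by $N$ the number of ideals and by $w$ the \emph{width} of $P$, i.e., the largest size of an antichain. We adjoin to $P$ a least element $\hz$, regarded as belonging to every ideal, and a greatest element $\ho$, which belongs to none.

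The \emph{order polytope}~\cite{Sta} of $P$ is
\[
\cO(P)=\{x\in[0,1]^P: x(e)\ge x(f)\text{ whenever }e<f\}.
\]
We extend each $x\in\cO(P)$ by $x(\hz)=1$ and $x(\ho)=0$. The polytope $\cO(P)$ is closed under convex combinations and under coordinatewise minima.

We write $\Ent(X)$ and $\Ent(X\mid Y)$ for the entropy and the conditional entropy of a random variable $X$ with finitely many values. The binary entropy function is $h(t)=-t\log t-(1-t)\log(1-t)$. It satisfies $h(t)\ge4t(1-t)$. For $a,b\ge0$, let
\[
\eta(a,b)=(a+b)\,h\Big(\frac{a}{a+b}\Big)=a\log\Big(1+\frac ba\Big)+b\log\Big(1+\frac ab\Big).
\]
Here and below, a term $a\log(1+b/a)$ equals $0$ when $a=0$. The function $\eta$ is continuous and nondecreasing in each argument, and
\begin{equation}\label{eta}
0\le\eta(a,b)\le a+b,\qquad \eta(a,b)\le a\log\Big(1+\frac ba\Big)+\frac a{\ln2}.
\end{equation}

\section{Facts about the graph of ideals}\label{sec:facts}

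We collect here the elementary properties on which the algorithm relies. None of them is new, and their proofs are deferred to the Appendix.

Let $G(P)$ be the graph whose vertices are the ideals of $P$, two ideals being adjacent when they differ in one element. It is a median graph with distance $|I\triangle J|$, and its pairs of complementary halfspaces are $H'_e=\{I: e\in I\}$ and $H''_e=\{I:e\notin I\}$ for $e\in P$~\cite{BaCo}. For a probability distribution $\mu$ on the ideals, the \emph{vector of weights} of $\mu$ is given by $x(e)=\mu(H'_e)$. A \emph{median} of $\mu$ is an ideal $M$ minimizing $\sum_I\mu(I)\,|M\triangle I|$.

\begin{lemma}[Weights of Halfspaces]\label{weights}
The vectors of weights of probability distributions on the ideals are exactly the points of $\cO(P)$.
\end{lemma}

\begin{lemma}[Majority Rule \cite{BaBa,BCCV,SoCh}]\label{majority}
For $x\in\cO(P)$, the set $M(x)=\{e\in P:x(e)>\frac12\}$ is an ideal. It is a median of every distribution whose vector of weights is $x$.
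\end{lemma}

\begin{lemma}[Chain Partition]\label{chains}
A partition of $P$ into $w$ chains can be computed in polynomial time. Moreover, $1\le w\le\log N$.
\end{lemma}

After some queries, let $D$ be the ideal generated by the elements with a positive answer and let $U$ be the filter generated by those with a negative answer. The elements of $R=P\setminus(D\cup U)$ are called \emph{undecided}. We set
\[
F(D,U)=\{x\in\cO(P): x=1\text{ on }D\text{ and }x=0\text{ on }U\},
\]
and we refer to the sets of this form as \emph{faces}.

\begin{lemma}[Faces]\label{faces}
Restriction to $R$ is a bijection from $F(D,U)$ onto $\cO(R)$.
\end{lemma}

\begin{lemma}[Data Location]\label{location}
An algorithm for the search problem solves the data location problem with the same number of queries.
\end{lemma}

\section{The relaxed entropy}\label{sec:entropy}

In this section we define $\Psi$, prove its concavity property, and show that it can be maximized in polynomial time. From now on, $C_1,\ldots,C_w$ is a fixed partition of $P$ into chains.

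\subsection{Definition and evaluation}
For $e\in C_j$, let $e^-$ be the element just below $e$ in $C_j$, with $e^-=\hz$ if $e$ is the least element of $C_j$. For $x\in\cO(P)$, set $\delta(e)=x(e^-)-x(e)\ge0$. Note that
\begin{equation}\label{sumdelta}
\sum_{e\in C_j}\delta(e)\le1\qquad\text{for every }j.
\end{equation}
For $A\subseteq\{1,\ldots,w\}$ and $e\in P$, let
\[
x^A(e)=\max\Big\{x(f): f\ge e,\ f\in\{\ho\}\cup\bigcup_{i\in A}C_i\Big\}
\qquad\text{and}\qquad b(e,A)=x(e)-x^A(e).
\]
Then $x^A\in\cO(P)$, $x^A\le x$, and $x^A=x$ on each chain $C_i$ with $i\in A$. The gap $b(e,A)$ is nonincreasing in $A$.

For a linear order $\pi$ on $\{1,\ldots,w\}$, let $A_\pi(j)$ be the set of indices preceding $j$. We define
\[
\Psi_\pi(x)=\sum_{j=1}^w\sum_{e\in C_j}\eta\big(\delta(e),\,b(e,A_\pi(j))\big)
\qquad\text{and}\qquad \Psi(x)=\E_\pi\,\Psi_\pi(x),
\]
where $\pi$ is uniformly random. We call $\Psi$ the \emph{relaxed entropy}. By~\eqref{eta}, $0\le\Psi\le n$. For a face $F$, let $\Phi(F)=\max_{x\in F}\Psi(x)$, and let $\Phi=\Phi(\cO(P))$.

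\begin{lemma}\label{evaluate}
For a rational $x\in\cO(P)$, the value $\Psi(x)$ can be computed within an error $\beta$ in time polynomial in $n$, the size of $x$, and $\log(1/\beta)$.
\end{lemma}

\begin{proof}
Let $e\in C_j$. Sort the indices $i\ne j$ by increasing value of $b(e,\{i\})$, and let $b_1\le\cdots\le b_{w-1}$ be these values. If the first index of the sorted list that belongs to $A_\pi(j)$ is the $k$th one, then $b(e,A_\pi(j))=b_k$. This happens when, among the first $k$ indices and $j$, the $k$th comes first in $\pi$ and $j$ comes second, so it has probability $\frac1{k(k+1)}$. With probability $\frac1w$ the set $A_\pi(j)$ is empty and the gap is $x(e)$. Hence $e$ contributes to $\Psi(x)$ the amount
\[
\frac{\eta(\delta(e),x(e))}{w}+\sum_{k=1}^{w-1}\frac{\eta(\delta(e),b_k)}{k(k+1)}.\qedhere
\]
\end{proof}

It is convenient to write $\Psi_\pi$ as a minimum of smooth functions. The \emph{list} of $\pi$ starts with $\hz,\ho$ and continues with the chains in the order $\pi$, each from bottom to top. A \emph{parent map} for $\pi$ assigns to each $e\in C_j$ an element $f(e)>e$ that is either $\ho$ or lies in a chain $C_i$ with $i\in A_\pi(j)$. Both $e^-$ and $f(e)$ precede $e$ in the list. Set
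\[
\Psi_{\pi,f}(x)=\sum_{e\in P}\eta\big(x(e^-)-x(e),\ x(e)-x(f(e))\big).
\]
Since $\eta$ is nondecreasing and the parents are chosen independently of each other,
\begin{equation}\label{minimum}
\Psi_\pi(x)=\min_f\Psi_{\pi,f}(x).
\end{equation}

\subsection{Concavity}
The true entropy of a random ideal, minus the entropy of one of its coordinates, is a conditional entropy, and so it is concave in the distribution. The next result says that the relaxation has the same property.

\begin{theorem}\label{concave}
For every $g\in P$, the function $x\mapsto\Psi(x)-h(x(g))$ is concave on $\cO(P)$. In particular, $\Psi$ is concave.
\end{theorem}

\begin{proof}
Minima and averages of concave functions are concave. By~\eqref{minimum}, it is thus enough to treat $\Psi_{\pi,f}(x)-h(x(g))$ for fixed $\pi$ and $f$. By continuity, it suffices to bound the second derivatives at an interior point $x$ of $\cO(P)$.

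For $e\in P$, put $a_e=x(e^-)-x(e)>0$ and $b_e=x(e)-x(f(e))>0$, and let
\[
\lambda_e=\frac{b_e}{a_e+b_e},\qquad v_e=\frac{a_eb_e}{a_e+b_e}.
\]
Then
\begin{equation}\label{average}
x(e)=\lambda_e\,x(e^-)+(1-\lambda_e)\,x(f(e)).
\end{equation}
Pick a direction $\Delta\in\R^P$, set $\Delta(\hz)=\Delta(\ho)=0$, and define
\[
\xi_e=\Delta(e)-\lambda_e\Delta(e^-)-(1-\lambda_e)\Delta(f(e)).
\]
The second derivative of $-(\ln2)\,\eta$ at $(a,b)$ in a direction $(a',b')$ is
\[
\frac{a'^2}{a}+\frac{b'^2}{b}-\frac{(a'+b')^2}{a+b}=\frac{(ba'-ab')^2}{ab(a+b)}.
\]
For the term of $e$ we have $a'=\Delta(e^-)-\Delta(e)$ and $b'=\Delta(e)-\Delta(f(e))$, so $b_ea'-a_eb'=-(a_e+b_e)\xi_e$ and this expression equals $\xi_e^2/v_e$. The second derivative of $-(\ln 2)\,h$ at $t$ is $1/(t(1-t))$. Therefore we have to prove that
\begin{equation}\label{fisher}
\frac{\Delta(g)^2}{x(g)(1-x(g))}\le\sum_{e\in P}\frac{\xi_e^2}{v_e}.
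\end{equation}

Following the list of $\pi$, define vectors $c_e\in\R^P$ by $c_{\hz}=c_{\ho}=0$ and
\[
c_e=\mathbf 1_e+\lambda_ec_{e^-}+(1-\lambda_e)c_{f(e)},
\]
where $\mathbf 1_e$ is the unit vector of $e$. By induction, $\Delta(e)=\sum_{p\in P}c_e(p)\xi_p$, and $c_e(p)=0$ if $p$ comes after $e$ in the list. Let $\Gamma(e,e')=\sum_{p\in P}c_e(p)c_{e'}(p)v_p$. We compare $\Gamma$ with the covariance $B(s,t)=\min\{s,t\}-st$ of the Brownian bridge.

\begin{lemma}\label{bridge}
For all $e,e'\in P\cup\{\hz,\ho\}$, $\Gamma(e,e')\le B(x(e),x(e'))$.
\end{lemma}

\begin{proof}
If $e$ or $e'$ is $\hz$ or $\ho$, both sides vanish. Let $e\in P$ and assume that the inequality holds for all pairs of elements preceding $e$ in the list.

First let $e'$ precede $e$. Since $c_{e'}(e)=0$,
\begin{align*}
\Gamma(e,e')&=\lambda_e\Gamma(e^-,e')+(1-\lambda_e)\Gamma(f(e),e')\\
&\le\lambda_eB(x(e^-),x(e'))+(1-\lambda_e)B(x(f(e)),x(e'))\le B(x(e),x(e')).
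\end{align*}
The last step uses~\eqref{average} and the concavity of $B$ in its first argument.

Now let $e'=e$. Write $\lambda=\lambda_e$, $s=x(e^-)$, and $t=x(f(e))$, so that $s>t$ and $v_e=\lambda(1-\lambda)(s-t)$. As $c_{e^-}(e)=c_{f(e)}(e)=0$, we get
\begin{align*}
\Gamma(e,e)&\le v_e+\lambda^2B(s,s)+2\lambda(1-\lambda)B(s,t)+(1-\lambda)^2B(t,t)\\
&=\lambda(1-\lambda)(s-t)+\lambda^2s+(1-\lambda^2)t-\big(\lambda s+(1-\lambda)t\big)^2\\
&=t+\lambda(s-t)-x(e)^2=x(e)-x(e)^2.\qedhere
\end{align*}
\end{proof}

By the Cauchy--Schwarz inequality and Lemma~\ref{bridge},
\[
\Delta(g)^2=\Big(\sum_pc_g(p)\xi_p\Big)^2\le\Gamma(g,g)\sum_p\frac{\xi_p^2}{v_p}\le x(g)(1-x(g))\sum_p\frac{\xi_p^2}{v_p}.
\]
This is~\eqref{fisher}, and Theorem~\ref{concave} follows.
\end{proof}

\subsection{Maximization over a face}
We use the following result of~\cite[Section~4.3]{GLS}. Let $K$ be a convex body, given with a ball $\mathbb B(a,r)\subseteq K$ and a ball containing $K$. Suppose that $K$ has a \emph{weak membership oracle}, which for a rational point $p$ and a rational $\beta>0$ correctly asserts either that $p$ is within distance $\beta$ of $K$ or that $\mathbb B(p,\beta)\not\subseteq K$. Then, for a rational linear function $\ell$ and a rational $\beta>0$, one can find in deterministic oracle-polynomial time a rational point $p$ within distance $\beta$ of $K$ such that $\ell(p)\ge\ell(q)-\beta$ whenever $\mathbb B(q,\beta)\subseteq K$.

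\begin{proposition}\label{optimize}
Given a face $F=F(D,U)$ and a rational $0<\gamma<1$, a rational point $x\in F$ with $\Psi(x)\ge\Phi(F)-\gamma$ can be computed in time polynomial in $n$ and the size of $\gamma$.
\end{proposition}

\begin{proof}
We may assume that $R\ne\varnothing$, and we identify $F$ with $\cO(R)$ by Lemma~\ref{faces}. By Theorem~\ref{concave}, the set $K=\{(x,t):x\in F,\ -1\le t\le\Psi(x)\}$ is convex. It lies in $[0,1]^R\times[-1,n]$, and Lemma~\ref{evaluate} provides a weak membership oracle. Let $x_0$ take the values $k/(|R|+1)$, $1\le k\le|R|$, in decreasing order along a linear extension of $R$. Then $K$ contains the ball with center $a=(x_0,-\frac12)$ and radius $r=1/(2n+2)$.

Apply the result above to the last coordinate $\ell$, with $\beta=\sigma r$ and $0<\sigma<1$. For each $q\in K$, the ball of radius $\beta$ around $(1-\sigma)q+\sigma a$ lies in $K$. Hence the returned point satisfies $\ell(p)\ge\Phi(F)-O(n\sigma)$. Write $p=q+\beta u$ with $q\in K$ and $\|u\|\le1$. Then $(p+\sigma a)/(1+\sigma)$ is a convex combination of $q$ and $a+ru$, so it is a rational point $(x,t)$ of $K$. It satisfies $\Psi(x)\ge t\ge\Phi(F)-O(n\sigma)$, and it remains to take for $\sigma$ a small constant multiple of $\gamma/n$.
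\end{proof}

\section{The maximum of the relaxed entropy}\label{sec:maximum}

We now compare $\Phi$ with $\log N$. One inequality comes from the chain rule for entropy. For the other we construct a random ideal.

\subsection{The lower bound}

\begin{proposition}\label{lower}
$\log N\le\Phi$.
\end{proposition}

\begin{proof}
Let $J$ be a uniformly random ideal, let $X_e$ be the indicator of $e\in J$, and let $x$ be the vector of weights of $J$. Fix $\pi$ and a parent map $f$. The variable $X_e$ is determined by $X_{e^-}$ and $X_{f(e)}$ unless $e^-\in J$ and $f(e)\notin J$. This event splits into two parts according to $X_e$, of probabilities $x(e^-)-x(e)$ and $x(e)-x(f(e))$. Revealing the variables along the list of $\pi$, we obtain
\[
\log N=\Ent(J)\le\sum_{e\in P}\Ent(X_e\mid X_{e^-},X_{f(e)})=\Psi_{\pi,f}(x).
\]
Minimizing over $f$ and averaging over $\pi$ gives $\log N\le\Psi(x)$.
\end{proof}

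\subsection{The upper bound}
For $\frac12\le\rho<1$, let
\[
c(\rho)=\frac1{\ln2}+1+2\log\frac1{1-\rho}+\frac{\rho}{1-\rho}\log\frac1\rho .
\]
In particular, $c(\frac12)=4+1/\ln2<5.45$.

\begin{theorem}\label{upper}
For every $x\in\cO(P)$ and every $\frac12\le\rho<1$, $\Psi(x)\le\rho^{-2}\log N+c(\rho)\,w$.
\end{theorem}

The level sets of $x$ give a random ideal with vector of weights $x$, but its entropy is at most $\log(n+1)$. To gain entropy, we will shift the values of $x$ along different chains by independent amounts before taking a level set. The chains are shifted in batches of geometrically growing sizes. The chains of a batch move simultaneously and leave all earlier batches in place.

\begin{proof}
Fix $x$ and $\rho$. For $j\notin A$, let
\[
\Lambda_j(A)=\sum_{e\in C_j}\delta(e)\log\Big(1+\frac{b(e,A)}{\delta(e)}\Big).
\]
For $p\in[0,1]$, let $A_j^p$ be a random set containing each index $i\ne j$ independently with probability $p$, and set $L(p)=\sum_j\E\,\Lambda_j(A_j^p)$. Since $\Lambda_j$ is nonincreasing in $A$, the function $L$ is nonincreasing.

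Let $\omega_1,\ldots,\omega_w$ be independent and uniform in $(0,1]$. Sorting them gives a uniformly random order $\pi$, and given $\omega_j=p$, the set $A_\pi(j)$ is distributed as $A_j^p$. By~\eqref{eta} and~\eqref{sumdelta},
\begin{equation}\label{integral}
\Psi(x)\le\frac w{\ln2}+\int_0^1L(p)\,dp\le\frac w{\ln2}+\sum_{s\ge1}(1-\rho)\rho^{s-1}L(\rho^s).
\end{equation}

We first measure the entropy created by shifting a single chain.

\begin{lemma}\label{onechain}
Let $j\notin A$, $0<\varepsilon\le1-\rho$, and $z\in\cO(P)$. Let $\alpha$ and $\theta$ be independent and uniform in $[0,1]$, and set
\[
x_\alpha=\rho x+(1-\rho-\varepsilon)z+\varepsilon\big(\alpha x+(1-\alpha)x^A\big).
\]
Let $K$ be the least element $e\in C_j$ with $x_\alpha(e)\le\theta$, or $\ho$ if there is none. Then
\[
\Ent(K\mid\theta)\ge\rho\big(\Lambda_j(A)-\log(2+1/\varepsilon)\big).
\]
\end{lemma}

\begin{proof}
For $e\in C_j$, write $b(e)=b(e,A)$ and $g_\alpha(e)=x_\alpha(e^-)-x_\alpha(e)$. Since $x,z,x^A\in\cO(P)$, we have
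\[
\rho\,\delta(e)\le g_\alpha(e)\le \bar g(e),\qquad\text{where }\ \bar g(e)=g_0(e)+\varepsilon\delta(e).
\]
Moreover, $\sum_{e\in C_j}\bar g(e)\le1+\varepsilon$ by~\eqref{sumdelta} applied to $x_0$ and to $x$.

Up to a null event, $K=e$ exactly when $x_\alpha(e)\le\theta<x_\alpha(e^-)$. Hence $\Pr(K=e)=\E\,g_\alpha(e)\ge\rho\,\delta(e)$. On the other hand, $K=e$ forces $x_\alpha(e)=x_0(e)+\alpha\varepsilon b(e)$ to lie in the interval $(\theta-\bar g(e),\theta]$. So, if $b(e)>0$, then $\Pr(K=e\mid\theta)\le\bar g(e)/(\varepsilon b(e))$ for every $\theta$. In the sums below, $e$ ranges over the elements of $C_j$ with $\delta(e)>0$. We deduce that
\[
\Ent(K\mid\theta)=\E\log\frac1{\Pr(K\mid\theta)}\ge\rho\sum_e\delta(e)\log\max\Big\{1,\frac{\varepsilon b(e)}{\bar g(e)}\Big\}.
\]
The inequality $1+uv\le\max\{1,u\}(1+v)$, valid for $u,v\ge0$, gives
\[
\Lambda_j(A)\le\sum_e\delta(e)\log\max\Big\{1,\frac{\varepsilon b(e)}{\bar g(e)}\Big\}+\sum_e\delta(e)\log\Big(1+\frac{\bar g(e)}{\varepsilon\delta(e)}\Big).
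\]
By~\eqref{sumdelta} and Jensen's inequality, the last sum is at most $\log(1+\sum_e\bar g(e)/\varepsilon)\le\log(2+1/\varepsilon)$. The lemma follows.
\end{proof}

Now fix $\omega_1,\ldots,\omega_w$. For $s\ge1$, let $S_s=\{j:\omega_j\le\rho^s\}$ and call $B_s=S_s\setminus S_{s+1}$ the $s$th \emph{batch}. Only finitely many batches are nonempty. Let $\alpha_1,\ldots,\alpha_w,\theta$ be independent and uniform in $[0,1]$. Define $y_s\in\cO(P)$ as the coordinatewise minimum of $x^{S_s}$ and of the points
\[
\alpha_j\,x^{S_s}+(1-\alpha_j)\,x^{S_s\setminus\{j\}},\qquad j\in B_s.
\]
Since $x^A\le x$, with equality on the chains indexed by $A$, the point $y_s$ has the following properties:
\begin{enumerate}
\item[(Y1)] $y_s$ depends only on the variables $\alpha_j$ with $j\in B_s$;
\item[(Y2)] if $j\in S_{s+1}$, then $y_s=x$ on $C_j$;
\item[(Y3)] if $j\in B_s$, then $y_s=\alpha_jx+(1-\alpha_j)x^{S_s\setminus\{j\}}$ on $C_j$.
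\end{enumerate}
Let $\varepsilon_s=(1-\rho)^2\rho^{s-1}$, so that $\sum_{s\ge1}\varepsilon_s=1-\rho$. Then
\[
x'=\rho x+\sum_{s\ge1}\varepsilon_sy_s
\]
belongs to $\cO(P)$, and $J=\{e\in P:x'(e)>\theta\}$ is a random ideal. Let $K_j$ be the least element of $C_j\setminus J$, or $\ho$ if there is none.

Consider $j\in B_s$. By (Y2) and (Y3), the point $x'$ coincides on $C_j$ with the point $x_\alpha$ of Lemma~\ref{onechain} for $\alpha=\alpha_j$, $\varepsilon=\varepsilon_s$, $A=S_s\setminus\{j\}$, and
\[
z=\frac1{1-\rho-\varepsilon_s}\Big(\sum_{t<s}\varepsilon_tx+\sum_{t>s}\varepsilon_ty_t\Big)\in\cO(P).
\]
By (Y1), $z$ depends only on $Z_s=(\alpha_i)_{i\in S_{s+1}}$. Thus $K_j$ is a function of $\theta$, $Z_s$, and $\alpha_j$. This has two consequences. The variables $K_i$, $i\in S_{s+1}$, are functions of $\theta$ and $Z_s$; and the variables $K_j$, $j\in B_s$, are independent given $\theta$ and $Z_s$. Revealing the batches by decreasing $s$ and applying Lemma~\ref{onechain} for each value of $Z_s$, we obtain
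\begin{align*}
\log N\ge\Ent(J\mid\theta)
&\ge\sum_{s\ge1}\Ent\big((K_j)_{j\in B_s}\,\big|\,\theta,(K_i)_{i\in S_{s+1}}\big)
\ge\sum_{s\ge1}\Ent\big((K_j)_{j\in B_s}\,\big|\,\theta,Z_s\big)\\
&=\sum_{s\ge1}\sum_{j\in B_s}\Ent(K_j\mid\theta,Z_s)
\ge\rho\sum_{s\ge1}\sum_{j\in B_s}\Big(\Lambda_j(S_s\setminus\{j\})-\log\frac2{\varepsilon_s}\Big).
\end{align*}
In the last step we also used $2+1/\varepsilon_s\le2/\varepsilon_s$.

This inequality holds for all $\omega_1,\ldots,\omega_w$, so we may average it. The event $j\in B_s$ has probability $(1-\rho)\rho^s$. It is independent of the set $S_s\setminus\{j\}$, which is distributed as $A_j^{\rho^s}$. After division by $\rho^2$, we get
\[
\sum_{s\ge1}(1-\rho)\rho^{s-1}L(\rho^s)\le\rho^{-2}\log N+w\sum_{s\ge1}(1-\rho)\rho^{s-1}\log\frac2{\varepsilon_s}.
\]
Since $\log(2/\varepsilon_s)=1+2\log\frac1{1-\rho}+(s-1)\log\frac1\rho$, the last sum equals $c(\rho)-1/\ln2$. Together with~\eqref{integral}, this proves Theorem~\ref{upper}.
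\end{proof}

Taking $\rho=\frac12$ and using Proposition~\ref{lower} and Lemma~\ref{chains}, we obtain:

\begin{corollary}\label{sandwich}
$\log N\le\Phi\le4\log N+5.45\,w\le9.45\log N$.
\end{corollary}

\section{The search problem}\label{sec:search}

\subsection{The main result}
The input is the poset $P$ and an oracle that tells whether a given element belongs to a hidden ideal $I$. The output is $I$.

\begin{theorem}\label{main}
There is a deterministic algorithm, running in time polynomial in $n$, that identifies the hidden ideal of any poset $P$ with at most $9\log N+14\,w$ queries, and in all cases with at most $22\log N$ queries.
\end{theorem}

\subsection{The majority rule for faces}
Set $\gamma=10^{-4}$. We call $x\in F$ \emph{nearly optimal} in a face $F$ if $\Psi(x)\ge\Phi(F)-\gamma$. By Lemmas~\ref{weights} and~\ref{majority}, $M(x)$ is then a median of a distribution on the ideals consistent with the answers. The next result replaces the fact that contradicting the true median halves the number of candidates.

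\begin{proposition}\label{drop}
Let $x$ be nearly optimal in $F=F(D,U)$, let $g\in M(x)\triangle I$, and let $F'$ be a face contained in $F$ on which the coordinate $g$ equals $1$ if $g\in I$ and $0$ otherwise. Then $\Phi(F')\le\Phi(F)-0.98$.
\end{proposition}

\begin{proof}
Pick $y\in F'$. Then $y(g)\in\{0,1\}$ and $p:=|x(g)-y(g)|\ge\frac12$. Let $\lambda=\frac1{100}$ and $z=(1-\lambda)x+\lambda y\in F$. Since $h(t)=h(1-t)$, we have $h(x(g))=h(p)$, $h(y(g))=0$, and $h(z(g))=h((1-\lambda)p)$. By Theorem~\ref{concave},
\[
\Phi(F)\ge\Psi(z)\ge(1-\lambda)\Psi(x)+\lambda\Psi(y)+\varphi(p),
\qquad\text{where }\ \varphi(p)=h((1-\lambda)p)-(1-\lambda)h(p).
\]
As $h'$ is decreasing, $\varphi$ is nondecreasing. Using $h(t)\ge4t(1-t)$, we get
\[
\varphi(p)\ge\varphi(\tfrac12)\ge(1-\lambda^2)-(1-\lambda)=\lambda(1-\lambda).
\]
Since $\Psi(x)\ge\Phi(F)-\gamma$, it follows that $\Psi(y)\le\Phi(F)-(1-\lambda)(1-\gamma/\lambda)=\Phi(F)-0.9801$.
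\end{proof}

\subsection{The algorithm}
Algorithm~\ref{alg} proceeds in rounds. In each round it computes a median $M$ by the majority rule and tests it on one chain.

\begin{algorithm}[ht]
\caption{SearchIdeal($P$)}\label{alg}
\DontPrintSemicolon
\KwData{A poset $P$ and a membership oracle for an ideal $I$}
\KwResult{The ideal $I$}
\Begin{
Partition $P$ into $w$ chains $C_1,\ldots,C_w$\;
$D\leftarrow\varnothing$, $U\leftarrow\varnothing$\;
\While{$R=P\setminus(D\cup U)$ is nonempty}{
Compute a nearly optimal point $x$ of $F(D,U)$\;
$M\leftarrow\{e\in P:x(e)>\frac12\}$\tcp*{majority rule}
Pick a chain $C_j$ that meets $R$\;
Query the greatest element of $C_j\cap R\cap M$, if this set is nonempty\;
Query the least element of $(C_j\cap R)\setminus M$, if this set is nonempty\;
Update $D$ and $U$ according to the answers\;
}
\Return{$D$}
}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{main}]
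At all times $D\subseteq I\subseteq P\setminus U$, so the algorithm returns $I$. Each round queries at least one undecided element, so there are at most $n$ rounds. By Lemma~\ref{chains} and Proposition~\ref{optimize}, the running time is polynomial in $n$.

A round makes at most two queries, and it is of one of two types. In the first type, all answers agree with $M$. Then the elements of $C_j\cap R\cap M$ enter $D$ and those of $(C_j\cap R)\setminus M$ enter $U$, so $C_j$ no longer meets $R$. There are at most $w$ such rounds.

In the second type, a queried element belongs to $M\triangle I$, and by Proposition~\ref{drop} the value $\Phi(F(D,U))$ decreases by at least $0.98$. This value starts at $\Phi$, never increases, and stays nonnegative. Hence there are at most $\Phi/0.98$ such rounds.

By Corollary~\ref{sandwich}, the number of queries is at most
\[
2w+\frac{2}{0.98}\,(4\log N+5.45\,w)\le8.2\log N+13.2\,w .
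\]
Since $w\le\log N$, this is at most $22\log N$.
\end{proof}

By Lemma~\ref{location}, we obtain:

\begin{corollary}
The data location problem in any poset can be solved in deterministic polynomial time by reading at most $22\log N$ entries.
\end{corollary}

\section{Vertex queries and counting}\label{sec:other}

\subsection{Vertex queries}
In a \emph{vertex query}, we propose an ideal $M$, and the oracle either confirms that $M=I$ or returns an element of $M\triangle I$. This is an equivalence query in the sense of learning theory. It covers the model of~\cite{EKS} in the graph $G(P)$, where the oracle returns the first edge of a shortest path from $M$ to $I$. There, one queries a median of the remaining candidates. Our algorithm needs neither the graph, which can have exponential size, nor this median.

\begin{proposition}
The hidden ideal can be found in deterministic polynomial time with at most $10\log N$ unsuccessful vertex queries.
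\end{proposition}

\begin{proof}
In each round, propose $M(x)$ for a nearly optimal point $x$ of $F(D,U)$. This is an ideal by Lemma~\ref{majority}. If an element $g$ is returned, we know whether $g\in I$, and we update $D$ and $U$. By Proposition~\ref{drop} and Corollary~\ref{sandwich}, this happens at most $\Phi/0.98\le10\log N$ times, and $\log N\le n$.
\end{proof}

\subsection{The logarithm of the number of ideals}
The relaxation estimates $\log N$ within a constant factor. The estimate is asymptotically exact when $w=o(\log N)$.

\begin{proposition}\label{count}
One can compute in deterministic polynomial time a rational number $Z$ with $\log N\le Z\le10\log N$. Moreover, $Z\le(1+\varepsilon)\log N+O(w\log(2/\varepsilon))$ for every $0<\varepsilon\le1$.
\end{proposition}

\begin{proof}
By Proposition~\ref{optimize} and Lemma~\ref{evaluate}, we can compute $Z$ with $\Phi\le Z\le\Phi+\frac12$. The first assertion follows from Corollary~\ref{sandwich} and $\log N\ge1$. The second follows from Theorem~\ref{upper} with $\rho=(1+\varepsilon)^{-1/2}$, for which $c(\rho)=O(\log(2/\varepsilon))$.
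\end{proof}

\begin{remark}
The majority rule holds in the domain of any event structure~\cite{BCCV}, but Theorem~\ref{main} and Proposition~\ref{count} do not extend to event structures with conflicts. If $n$ events are pairwise in conflict, there are $N=n+1$ configurations, and $n$ membership queries are needed to identify the empty one. Next, take the vertices of an $n$-vertex graph as events, its edges as conflicts, and the trivial order. The configurations are then the independent sets. If $k$ is the independence number, then $k\le\log N\le k\log(n+1)$. Since approximating $k$ within $n^{1-\varepsilon}$ is NP-hard for every $\varepsilon>0$~\cite{Zu}, so is approximating $\log N$ within a constant factor.
\end{remark}

\appendix
\section{Proofs from Section~\ref{sec:facts}}

\begin{proof}[Proof of Lemma~\ref{weights}]
If $e<f$, then $H'_f\subseteq H'_e$, so every vector of weights lies in $\cO(P)$. Conversely, let $x\in\cO(P)$ and let $\theta$ be uniform in $[0,1]$. Then $\{e:x(e)>\theta\}$ is a random ideal that contains each $e$ with probability $x(e)$.
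\end{proof}

\begin{proof}[Proof of Lemma~\ref{majority}]
If $e<f$ and $x(f)>\frac12$, then $x(e)>\frac12$, so $M(x)$ is an ideal. For any $M\subseteq P$,
\[
\sum_I\mu(I)\,|M\triangle I|=\sum_{e\in M}(1-x(e))+\sum_{e\notin M}x(e),
\]
and the choice $M=M(x)$ minimizes the contribution of every element.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{chains}]
The partition exists by Dilworth's theorem~\cite{Di} and is found by bipartite matching~\cite{Fu}. The $2^w$ subsets of a largest antichain generate distinct ideals, so $2^w\le N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{faces}]
Restriction is injective and maps $F(D,U)$ into $\cO(R)$. Extend $x\in\cO(R)$ by $1$ on $D$ and by $0$ on $U$, and let $e<f$. If $e\in D$ or $f\in U$, then $x(e)\ge x(f)$ holds trivially. Otherwise, since $D$ is an ideal and $U$ is a filter, both $e$ and $f$ lie in $R$. Hence the extension belongs to $F(D,U)$.
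\end{proof}

\begin{proof}[Proof of Lemma~\ref{location}]
Let $t:P\to\R$ be the order-preserving table, and let $I=\{e:t(e)<\alpha\}$. Reading $t(e)$ answers the query ``is $e\in I$?''. If $e$ is a minimal element of $P\setminus I$, then $I\cup\{e\}$ is an ideal that differs from $I$ only at $e$. So an algorithm that identifies $I$ reads all these minimal elements. If $t(f)=\alpha$ for some $f$, then one of them satisfies $e\le f$, and therefore $\alpha\le t(e)\le t(f)=\alpha$. Thus $\alpha$ is in the table if and only if it is among the entries read.
\end{proof}

\end{document}
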